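\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\ang}[1]{\langle #1 \rangle}
\newcommand{\tp}{{\tilde p}}
\newcommand{\tq}{{\tilde q}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[The unitarity threshold for Dirac equations]{The unitarity threshold for Dirac equations with rough time-dependent potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Dirac equation with a Hermitian potential formally conserves the $L^2$ norm. When the potential is unbounded and depends on time, however, it need not define a dynamics at all. We determine, for every $n\ge2$ and $1<p<\infty$, exactly which of the classes $L^\infty_tW^{s,p}(\R^n)$ guarantee a unique unitary propagator. For $H^s(\R^3)$ the necessary and sufficient condition is $s\ge\sqrt5/2$, whereas the classical theory requires $s>3/2$. Below the threshold, a small electric potential which is smooth off one point of space-time can drive all the charge of a solution into that point, where it disappears. In particular, neither finite field energy nor membership in every $L^p$, $p<\infty$, ensures unitarity.
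\end{abstract}

\maketitle
\tableofcontents

\section{Dirac equations with time-dependent potentials}

Let $n\ge2$ and $M\in\R$, and let $\alpha_1,\dots,\alpha_n,\beta$ be anticommuting Hermitian matrices whose squares are the identity. With $D=-i\nabla$ and $\I=[-1,1]$, consider
\begin{equation}\label{dirac}
 i\partial_t\psi=\bigl(\alpha\cdot D+M\beta+V(t,x)\bigr)\psi,
 \qquad (t,x)\in\I\times\R^n .
\end{equation}
A \emph{potential} is a Hermitian matrix function $V\in L^1(\I;L^2+L^\infty)$. The main example is the electromagnetic potential $V=A_0-\alpha\cdot A$. The \emph{charge} of $\psi$ at time $t$ is $\norm{\psi(t)}_2^2$.

\begin{definition}
A \emph{weak solution} is a weakly continuous map $\psi\colon\I\to L^2$ satisfying \eqref{dirac} in the sense of distributions. The potential is \emph{unitary} if, for all $t_0\in\I$ and $f\in L^2$, there is exactly one weak solution with $\psi(t_0)=f$, and its charge is constant.
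\end{definition}

For a unitary potential the solutions are strongly continuous, and the maps $\psi(t_0)\mapsto\psi(t)$ form a unitary propagator.

\begin{definition}
Let $s\ge0$ and $1<p<\infty$, and let $W^{s,p}$ be the Bessel potential space on $\R^n$. The pair $(s,p)$ is \emph{admissible} if every potential in $L^\infty(\I;W^{s,p})$ is unitary.
\end{definition}

Background on \eqref{dirac} can be found in \cite{Thaller}. The Dyson series shows that every $V\in L^1_tL^\infty_x$ is unitary, so $(s,p)$ is admissible if $s>n/p$. The results known to us for locally unbounded potentials all need more than a bound on a spatial norm. Kato's theory \cite{Kato70} needs a time derivative; for $n=3$ it covers $V\in C^1_t(L^r+L^\infty)$, $r>3$, as quoted in \cite[Proposition 2]{GM}. Coulomb singularities on regular subluminal trajectories are treated in \cite{KY,CSN}. The rough potentials in the Maxwell--Dirac system \cite{DFS} solve a wave equation. As far as we know, it has been an open question whether any pair with $s<n/p$ is admissible, and whether integrability alone can suffice, as it does for the Schr\"odinger equation.

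We answer both questions by finding all admissible pairs:
\begin{itemize}
\item There are two necessary conditions, each stronger than the scaling condition $s\ge n/p-1$.
\item Together they are sufficient, also in the case of equality.
\item For every $p$ the resulting threshold lies strictly between $0$ and $n/p$.
\end{itemize}

The notation $A\lesssim B$ means $A\le CB$ with $C$ depending only on quantities held fixed, and $A\sim B$ means that both $A\lesssim B$ and $B\lesssim A$. We set $\ang{x}=(1+|x|^2)^{1/2}$, and a prime on an exponent denotes its H\"older conjugate.

\section{The unitarity law}

\subsection{Necessary conditions}

Put $\kappa=(n-1)/p$, and let $a_\kappa\in(0,1)$ be given by
\begin{equation}\label{root}
 a_\kappa(2-a_\kappa)=\kappa(1-a_\kappa),
 \qquad\text{that is,}\qquad
 a_\kappa=1+\frac\kappa2-\sqrt{1+\frac{\kappa^2}4}.
\end{equation}
The two conditions are
\begin{align}
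 \label{ball} s&\ge\frac np-\frac12 &&\text{(ball)},\\
 \label{plate} s&\ge\frac np-a_\kappa &&\text{(plate)}.
\end{align}
The tags give the shape of the region in which the corresponding counterexample accelerates the particle. Since $a_\kappa$ increases with $\kappa$ and $a_{3/2}=1/2$, the stronger condition is \eqref{plate} for $\kappa<3/2$ and \eqref{ball} for $\kappa>3/2$.

Call $V$ \emph{absorbing} if it is real, scalar, compactly supported and $C^\infty$ off the origin of space-time, and if \eqref{dirac} has a weak solution with
\begin{equation}\label{absorb}
 \norm{\psi(t)}_2=1\ \ (t<0),\qquad
 |\psi(t)|^2\rightharpoonup\delta_0\ \ (t\uparrow0),\qquad
 \psi(t)=0\ \ (t\ge0).
\end{equation}

\begin{theorem}\label{thm:neg}
If \eqref{ball} or \eqref{plate} fails, there are absorbing potentials of arbitrarily small norm in $C(\I;W^{s,p})$. There is also an absorbing potential which belongs to $C(\I;L^p)$ for all $p<\infty$.
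\end{theorem}

An absorbing potential violates both conservation of charge and backward uniqueness. The reflection $(t,x)\mapsto(-t,-x)$ changes the signs of $M$ and $V$, so forward uniqueness can fail as well. Moreover, any solution $\varphi$ with $\varphi(-1)$ not orthogonal to $\psi(-1)$ loses charge at $t=0$. Indeed, $\ang{\varphi(t),\psi(t)}$ is constant for $t<0$ while $\psi(t)\rightharpoonup0$, so $\varphi(t)$ has no strong limit.

\subsection{Comparison with the Schr\"odinger equation}

Yajima \cite{Yajima} proved that $-\Delta+V(t,x)$ generates a unitary propagator whenever $V\in L^q_tL^p_x$ is real, $p\ge1$ and $1/q+n/(2p)<1$. Thus every subcritical Lebesgue condition suffices there. By Theorem \ref{thm:neg}, no such condition with $p<\infty$ suffices for the Dirac equation.

\subsection{The admissible pairs}

Our main result is the following.

\begin{theorem}\label{thm:main}
Let $n\ge2$. The pair $(s,p)$ is admissible if and only if \eqref{ball} and \eqref{plate} hold.
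\end{theorem}

\begin{remark}
For $p=2$ the condition reads
\[
 s\ge\frac{\sqrt{17}-1}4\quad(n=2),\qquad
 s\ge\frac{\sqrt5}2\quad(n=3),\qquad
 s\ge\frac{n-1}2\quad(n\ge4).
\]
Since $\sqrt5/2>1$, an external electric field $-\nabla V$ on $\R^{1+3}$ can destroy unitarity although its energy is uniformly small.
\end{remark}

The sufficiency holds with less integrability in time.

\begin{theorem}\label{thm:pos}
Assume \eqref{ball} and \eqref{plate}. Let $1<q\le\infty$ satisfy
\begin{equation}\label{q}
 \frac1q+\frac12\min\Bigl(\kappa,\frac32\Bigr)<1,
\end{equation}
and if $\kappa=3/2$ assume also $q\ge p$. Then every Hermitian $V\in L^q(\I;W^{s,p})$ is a unitary potential.
\end{theorem}

\begin{remark}
Theorem \ref{thm:neg} shows that the range of $s$ is sharp for each such $q$. For smaller $q$ the two conditions remain necessary, but we do not determine the threshold.
\end{remark}

\subsection{Outline of paper}

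Theorem \ref{thm:main} follows from Theorems \ref{thm:neg} and \ref{thm:pos}. The first of these is proved in \S\ref{sec:counter}. In \S\ref{sec:prelim} we set up the dyadic estimates, which are applied to an arbitrary weak solution in \S\ref{sec:bounds}. In \S\ref{sec:charge} we deduce that no charge escapes to infinite frequency, and complete the proof of Theorem \ref{thm:pos}.

\section{Counterexamples}\label{sec:counter}

Write $x=(x_1,y)$ with $y\in\R^d$, $d=n-1$. We construct a wave packet which moves along the $x_1$-axis with momentum $\lambda(t)\to\infty$. A moving well keeps it from spreading in $y$, while a second field accelerates and shortens it. Trapping of waves by rough coefficients was used by Smith and Sogge \cite{SS} and Smith and Tataru \cite{ST} to disprove Strichartz estimates. Here the packet must also stay very short, so we need a well which causes almost no dispersion in $x_1$.

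\subsection{A well with prescribed dispersion}

\begin{lemma}\label{lem:well}
Let $J\ge2$. There are real functions $W_\sigma\in C_c^\infty(\R^d)$, smooth in $\sigma$ and supported in a fixed ball, such that for $(k,\sigma)$ near $(1,0)$ the operator
\[
 h_{k,\sigma}=-\frac1{2k}\Delta_Y+W_\sigma(Y)
\]
has a simple negative eigenvalue
\begin{equation}\label{band}
 E(k,\sigma)=-\frac k2-\sigma(k-1)^2+O(|k-1|^J).
\end{equation}
Both $E$ and a real normalized eigenfunction $\phi_{k,\sigma}\in\mathcal S(\R^d)$ depend smoothly on $(k,\sigma)$.
\end{lemma}

\begin{proof}
Let $\mathcal W$ be the closure of the real test functions in the norm of multipliers $H^1\to H^{-1}$. It contains $W_*=-\frac12\Delta|Y|$, which is $-(d-1)/(2|Y|)$ for $d\ge2$ and $-\delta_0$ for $d=1$. Elements of $\mathcal W$ are form-compact relative to $-\Delta$, and
\[
 \Bigl(-\frac1{2k}\Delta+W_*\Bigr)e^{-k|Y|}=-\frac k2e^{-k|Y|}.
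\]
This eigenfunction is positive, so $-k/2$ is the ground state energy and is simple and isolated. Hence it continues to an analytic simple eigenvalue $\mathcal E(k,W)$ of $-\Delta/(2k)+W$ for $(k,W)$ near $(1,W_*)$ in $\R\times\mathcal W$. The derivative of $\mathcal E$ at $(k,W_*)$ in the direction $Z\in\mathcal W$ is $c_d\,k^d\int Z e^{-2k|Y|}\,dY$, with $c_d>0$.

At $k=1$, the function $\partial_k^j(k^de^{-2k|Y|})$ is $e^{-2|Y|}$ times a polynomial in $|Y|$ of degree exactly $j$. These functions are linearly independent. We can therefore choose real $Z_0,\dots,Z_J\in C_c^\infty$ such that the map
\[
 \R^{J+1}\ni c\longmapsto
 \Bigl(\partial_k^j\mathcal E\bigl(1,W+\textstyle\sum_i c_iZ_i\bigr)\Bigr)_{0\le j\le J}
\]
has invertible derivative at $c=0$ when $W=W_*$. For $(W,\sigma)$ near $(W_*,0)$, the implicit function theorem gives a smooth $c(W,\sigma)$ for which this jet equals the jet of $-k/2-\sigma(k-1)^2$. Fix $W\in C_c^\infty$ close to $W_*$ and set $W_\sigma=W+\sum c_i(W,\sigma)Z_i$.

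Finally, $\phi_{k,\sigma}$ is smooth with values in $H^1$. Iterating the identity $\phi=-(-\Delta/(2k)-E)^{-1}W_\sigma\phi$ shows that it is smooth with values in $\mathcal S$.
\end{proof}

\subsection{The collapsing wave packet}

Let $\lambda,T,\varepsilon,\ell$ be positive smooth functions of small $t<0$, and put
\[
 w=(T/\lambda)^{1/2},\qquad b=\varepsilon\lambda,\qquad
 \rho=\dot b/b,\qquad \sigma=\rho T/\varepsilon^2 .
\]
The packet will have width $w$ and length $1/b$, and the well will have depth of order $1/T$. Assume that as $t\uparrow0$, for some $J\ge2$,
\begin{gather}
 \label{H1}
 \rho\to\infty,\qquad \rho w\to0,\qquad
 |\partial_t^jX|\lesssim\rho^jX\quad(X=\lambda,T,\varepsilon;\ j=1,2),\\
 \label{H2}
 \varepsilon\lesssim\rho^{-1},\qquad
 \rho^{-J}+\lambda^{-1/3}\lesssim T\lesssim\varepsilon^2\rho^{-2},\qquad
 \rho/b\lesssim\ell\le w .
\end{gather}
It follows that $\lambda,b\to\infty$ and
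\begin{equation}\label{H3}
 \varepsilon+\sigma+T\rho\lesssim\rho^{-1},\qquad
 \rho/\varepsilon\lesssim T^{-1},\qquad
 (\lambda w)^{-1}\lesssim T .
\end{equation}
Define $x_*(t)$ by $\dot x_*=1-1/(2\lambda T)$ and $x_*(0)=0$, and set $z=x_1-x_*(t)$. Fix an even real $\chi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. For small $t<0$ let
\begin{equation}\label{V}
\begin{aligned}
 V&=T^{-1}W_\sigma\Bigl(\frac yw\Bigr)\chi\Bigl(\frac zw\Bigr)
   +P\,\chi\Bigl(\frac z\ell\Bigr)\chi\Bigl(\frac{|y|}{\rho w}\Bigr),\\
 P&=-\dot\lambda z+\frac\rho2(1-b^2z^2).
\end{aligned}
\end{equation}
Multiply $V$ by a smooth time cutoff equal to $1$ near $t=0$, with support as small as we please, and extend it by zero to the rest of $\I$. The support of $V(t)$ shrinks to the origin as $t\uparrow0$, so $V$ is smooth off $(0,0)$.

\begin{proposition}\label{prop:collapse}
Assume \eqref{H1} and \eqref{H2}, and that $V\in L^\infty_tL^2_x$. Then $V$ is absorbing.
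\end{proposition}

\begin{proof}
\emph{Step 1: Change of variables.} Let $V^0=T^{-1}W_\sigma(y/w)+P$ and $\mathcal D=\sum_{j\ge2}\alpha_jD_j+M\beta$. Then $\mathcal D$ anticommutes with $\alpha_1$, and $\mathcal D^2=-\Delta_y+M^2$. In the coordinates $(t,z,y)$,
\begin{equation}\label{moving}
\begin{gathered}
 i\partial_t|_x-\alpha\cdot D-M\beta-V^0=\mathcal L+(1-\alpha_1)D_z-\mathcal D,\\
 \mathcal L=i\partial_t-\frac{D_z}{2\lambda T}-V^0 .
\end{gathered}
\end{equation}
Take the unitary Fourier transform in $z$, and represent a function $f$ by its \emph{profile} $F$:
\[
 \hat f(t,\xi,y)=(bw^d)^{-1/2}F(t,\eta,Y),\qquad
 \xi=\lambda k,\quad k=1+\varepsilon\eta,\quad Y=y/w .
\]
This preserves the $L^2$ norm, and $z$ becomes $ib^{-1}\partial_\eta$. The term $-i(\dot\lambda/b)\partial_\eta$ produced by $i\partial_t$ cancels against the linear part of $P$. Thus, on profiles,
\begin{equation}\label{L}
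 \mathcal L=\mathcal L_0-T^{-1}\Bigl(W_\sigma+\frac k2\Bigr),\qquad
 \mathcal L_0=i\partial_t+\rho\,\mathcal B-i\frac{\dot w}w\mathcal A,
\end{equation}
where
\[
 \mathcal A=Y\cdot\nabla_Y+\frac d2,\qquad
 \mathcal B=-i\Bigl(\eta\partial_\eta+\frac12\Bigr)-\frac12\partial_\eta^2-\frac12 .
\]
In this proof, $O(A)$ denotes a profile which, divided by $A(t)$, stays bounded in the Schwartz space of $(\eta,Y)$.

\emph{Step 2: The large component.} The Gaussian $G=e^{-(1+i)\eta^2/2}$ satisfies $\mathcal BG=-\eta^2G$. Write $\phi=\phi_{1,0}$. Since $\phi$ is real, $\mathcal A\phi\perp\phi$, so the equation
\[
 (h_{1,0}+\tfrac12)\phi^\sharp=-i\mathcal A\phi
\]
has a solution, which lies in $\mathcal S$ by the argument used for $\phi$. This is the usual adiabatic corrector, cf.\ \cite{Kato50}. Let $\chi_0$ be a cutoff equal to $1$ near $k=1$ and supported where Lemma \ref{lem:well} applies, and set
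\[
 F=\chi_0(k)G(\eta)\Bigl(\phi_{k,\sigma}(Y)+T\frac{\dot w}w\phi^\sharp(Y)\Bigr).
\]
By \eqref{H1} and \eqref{H3}, $F=G\phi+O(\rho^{-1})$ and $\partial_tF=O(1)$. Hence
\[
 \mathcal L_0F=-\rho\eta^2G\phi-i\frac{\dot w}wG\mathcal A\phi+O(1).
\]
On the other hand, $\sigma(k-1)^2=T\rho\eta^2$ and $\varepsilon^J\lesssim T$. Therefore \eqref{band} and \eqref{H3} give
\[
 T^{-1}\Bigl(h_{k,\sigma}+\frac k2\Bigr)F
 =-\rho\eta^2G\phi-i\frac{\dot w}wG\mathcal A\phi+O(1).
\]
Since $\Delta_y/(2\xi)=T^{-1}\Delta_Y/(2k)$, subtraction yields
\begin{equation}\label{paraxial}
 \Bigl(\mathcal L+\frac{\Delta_y}{2\xi}\Bigr)F=O(1).
\end{equation}

\emph{Step 3: The small component.} Choose a constant vector $\mathbf e$ with $\alpha_1\mathbf e=\mathbf e$ and $|\mathbf e|=1/\norm G_2$. Let $f$ have profile $F\mathbf e$, and put
\[
 g=(2D_z)^{-1}\mathcal Df,\qquad \tilde\psi=f+g .
\]
Then $\alpha_1g=-g$. By \eqref{H3}, the profile of $g$ is $O(T)$ and its time derivative is $O(\rho T)$. So the profile of $\mathcal Lg$ is $O(1)$, by \eqref{L}. The operator \eqref{moving} maps $\tilde\psi$ to
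\[
 \mathcal Lf-\mathcal Dg+\mathcal Lg
 =\Bigl(\mathcal L+\frac{\Delta_y-M^2}{2D_z}\Bigr)f+\mathcal Lg,
\]
which is bounded in $L^2$ by \eqref{paraxial}.

In physical space, $\tilde\psi=(bw^d)^{1/2}e^{i\lambda z}\Psi(t,bz,y/w)$ with $\Psi(t)$ bounded in $\mathcal S$. The difference $V-V^0$ vanishes unless $|bz|+|y/w|\gtrsim\rho$, and $|V-V^0|\lesssim T^{-1}\ang{bz}^2$ by \eqref{H3}. Thus $\norm{(V-V^0)\tilde\psi}_2\lesssim T^{-1}\rho^{-J}\lesssim1$. We have shown that, as $t\uparrow0$,
\begin{equation}\label{residual}
 \norm{(i\partial_t-\alpha\cdot D-M\beta-V)\tilde\psi}_2\lesssim1,\qquad
 \norm{\tilde\psi}_2\to1,\qquad |\tilde\psi|^2\rightharpoonup\delta_0 .
\end{equation}

\emph{Step 4: The exact solution.} The potential is bounded on compact subintervals of $[-1,0)$, so it has a unitary propagator $U(t,t')$ there. By \eqref{residual}, $U(-1,t)\tilde\psi(t)$ is Lipschitz in $t$ with values in $L^2$, hence has a limit $\psi_0$ of norm $1$. Put $\psi(t)=U(t,-1)\psi_0$ for $t<0$. Then $\norm{\psi(t)-\tilde\psi(t)}_2\to0$, so $|\psi(t)|^2\rightharpoonup\delta_0$ and $\psi(t)\rightharpoonup0$ in $L^2$. Extend $\psi$ by zero to $t\ge0$. The extension is weakly continuous, so no boundary term arises at $t=0$, and it is a weak solution satisfying \eqref{absorb}.
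\end{proof}

It remains to estimate $V$. Put $a=n/p-s$. Suppose a function is supported on a set of measure $v$, and its derivatives of each order $j\ge0$ are $\lesssim Ar^{-j}$, where $r\le1$. By interpolation its $W^{s,p}$ norm is $\lesssim Ar^{-s}v^{1/p}$. Applying this to the two terms of \eqref{V}, with $r=w$ and $r=\ell$, we get
\begin{equation}\label{Vnorm}
 \norm{V(t)}_{W^{s,p}}\lesssim
 T^{-1}w^a+\rho^{1+\kappa}(\lambda\ell+b^2\ell^2)\,\ell^a\,(w/\ell)^\kappa .
\end{equation}

In the next two examples $\lambda=|t|^{-L}$ and all the parameters are powers of $|t|$, so $\rho\sim|t|^{-1}$. Conditions \eqref{H1} and \eqref{H2} hold if first $L$ and then $J$ is chosen large. The exponents $C$ below do not depend on $L$. In both examples $|V|\lesssim|t|^{-3}w^{-1/2}$, and $V(t)$ is supported in a ball of radius $\lesssim w/|t|$. Hence $\norm{V(t)}_2\to0$ for large $L$.

\subsection{Necessity of \eqref{ball}}

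Suppose $a>1/2$, and choose
\[
 T=\lambda^{-1/3},\qquad \varepsilon=|t|^{-1}\lambda^{-1/6},\qquad
 \ell=w=\lambda^{-2/3}.
\]
Then $T^{-1}=\lambda\ell=t^2b^2\ell^2=w^{-1/2}$. The right side of \eqref{Vnorm} is $\lesssim|t|^{-C}w^{a-1/2}$, which tends to zero for large $L$.

\subsection{Necessity of \eqref{plate}}

Suppose $a>a_\kappa$. By the previous example we may assume $a_\kappa\le1/2$. Choose
\[
 T=\lambda^{-a_\kappa/(2-a_\kappa)},\qquad \varepsilon=|t|,\qquad
 \ell=t^{-2}\lambda^{-1}.
\]
Then $w=\lambda^{-1/(2-a_\kappa)}$ and $T=w^{a_\kappa}\ge\lambda^{-1/3}$. By \eqref{root}, $(\lambda w)^\kappa=\lambda^{a_\kappa}$. The right side of \eqref{Vnorm} is therefore
\[
 \lesssim w^{a-a_\kappa}+|t|^{-C}\lambda^{a_\kappa-a},
\]
which tends to zero for large $L$.

In both examples $V\in C(\I;W^{s,p})$, and the time cutoff makes its norm as small as we like.

\subsection{A potential in every $L^p$}

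Choose
\[
 \lambda=e^{1/|t|},\qquad T=t^8,\qquad \varepsilon=t^2,\qquad
 \ell=t^{-4}\lambda^{-1},\qquad J=4 .
\]
Then $\rho\sim t^{-2}$, and \eqref{H1} and \eqref{H2} hold. We have $|V|\lesssim t^{-8}$, while the support of $V(t)$ has measure $\lesssim e^{-1/|t|}$. So $\norm{V(t)}_p\to0$ for every $p<\infty$. This finishes the proof of Theorem \ref{thm:neg}.

\section{Notation and preliminaries}\label{sec:prelim}

From now on we assume the hypotheses of Theorem \ref{thm:pos}. The notation of \S\ref{sec:counter} is no longer in force, except for $\chi$.

\subsection{Exponents}

Decreasing $s$ and $q$ if necessary, we may assume $q<\infty$ and
\[
 s=\frac np-a,\qquad a=\min\Bigl(a_\kappa,\frac12\Bigr).
\]
If $\kappa\le3/2$, let $\theta=\kappa$. If $\kappa>3/2$, take $\theta\in(3/2,\kappa]$ close to $3/2$. In either case \eqref{q} allows us to assume $\theta q'<2$. Define $\omega$ by
\[
 2\omega=\theta\,\frac{1-a}{2-a}-a .
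\]
By \eqref{root}, $\omega=0$ in the first case, and $\omega>0$ in the second. Hence $a<\theta/2$. Since $s>\theta-a$, we obtain
\begin{equation}\label{exps}
 0<a<\theta/2<s,\qquad 0\le2\omega<s .
\end{equation}
Put $\tp=2p'$ and $\tq=2q'$, so that $1/p+2/\tp=1/q+2/\tq=1$ and $\tq>2$.

\subsection{Dyadic decompositions}

The letters $\lambda,\mu,\nu,\Lambda$, with or without subscripts, denote numbers in $\{1,2,4,\dots\}$. Let $S_\lambda=\chi(|D|/\lambda)$, $\Delta_1=S_1$ and $\Delta_\lambda=S_\lambda-S_{\lambda/2}$ for $\lambda\ge2$, and write $f_\lambda=\Delta_\lambda f$. Set
\[
 m(t)=1+\norm{V(t)}_{W^{s,p}},\qquad
 m_\nu(t)=\nu^s\norm{V_\nu(t)}_p\lesssim m(t).
\]
Each $V_\nu$ is Hermitian. Since $s>0$ and $a<n/2$, Bernstein's inequality shows that $\sum V_\nu$ converges absolutely in $L^1_tL_x^{\max(p,2)}$. In particular $V$ is a potential.

Tile frequency space by cubes $Q$ of side $\mu$, and let $\sum P_Q=1$ be a smooth partition of unity adapted to the doubled cubes. Define the translation invariant norms
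\[
 |f|_\mu=\Bigl(\sum_Q\norm{P_Qf}_{\tp}^2\Bigr)^{1/2},\qquad
 |f|^*_\mu=\Bigl(\sum_Q\norm{P_Qf}_{\tp'}^2\Bigr)^{1/2}.
\]
For $f$ with Fourier support in $|\xi|\lesssim\mu$ they are comparable to $\norm f_{\tp}$ and $\norm f_{\tp'}$. If $W$ has Fourier support in $|\xi|\le2\mu$, multiplication by $W$ couples each cube to boundedly many others. The inequalities of H\"older and Bernstein therefore give
\begin{equation}\label{cubes}
 |\ang{f,g}|\lesssim|f|_\mu^*|g|_\mu,\qquad
 |Wf|_\mu^*\lesssim\norm W_p|f|_\mu,\qquad
 |f|_\mu\lesssim\mu^{n/(2p)}\norm f_2 .
\end{equation}

\subsection{Short-time Strichartz estimates}

Let $0<\delta<1$ be a constant to be chosen later, and define
\begin{gather*}
 T_\lambda=\delta\lambda^{-a/(2-a)},\qquad
 w_\lambda=(T_\lambda/\lambda)^{1/2}=\delta^{1/2}\lambda^{-1/(2-a)},\\
 e_{\lambda,\mu}=\mu^{a/2}\ang{\mu w_\lambda}^{-\theta/2},\qquad
 e_\lambda=e_{\lambda,\lambda}.
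\end{gather*}
Until $\delta$ is fixed, implicit constants are independent of it unless otherwise indicated. Since $0<a<\theta$,
\begin{equation}\label{e}
 T_\lambda\sum_\mu e_{\lambda,\mu}^2\lesssim T_\lambda w_\lambda^{-a}=\delta^{1-a/2},
 \qquad e_\lambda\sim_\delta\lambda^{-\omega}.
\end{equation}

The next lemma is a short-time form of the improved Strichartz estimate of Klainerman and Tataru \cite{KT}.

\begin{lemma}\label{lem:str}
Let $I$ be an interval of length at most $T=T_\lambda$, and let $t_I\in I$. Suppose that on $I$
\[
 (i\partial_t-\alpha\cdot D)u=H+\sum_{\nu\le\lambda}F^\nu,
\]
where all functions have Fourier support in that of $\Delta_\lambda$. Then for $\mu\le\lambda$,
\begin{multline*}
 \mu^{-s/2}\bigl\||u|_\mu\bigr\|_{L^{\tq}(I)}
 \lesssim T^{1/\tq}e_{\lambda,\mu}\bigl(\norm{u(t_I)}_2+\norm H_{L^1(I;L^2)}\bigr)\\
 +T^{2/\tq}e_{\lambda,\mu}\sum_{\nu\le\lambda}
 e_{\lambda,\nu}\,\nu^{s/2}\bigl\||F^\nu|^*_\nu\bigr\|_{L^{\tq'}(I)} .
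\end{multline*}
\end{lemma}

\begin{proof}
Let $\tilde P$ be a smooth cutoff to a slight enlargement of the support of $P_Q\Delta_\lambda$, where $Q$ has side $\mu$. We claim that for $|t|\le1$
\[
 \norm{e^{-it\alpha\cdot D}\tilde P^2}_{L^1\to L^\infty}
 \lesssim\mu^n\ang{t\mu^2/\lambda}^{-(n-1)/2}.
\]
This is trivial for $\lambda=1$. Otherwise write $e^{-it\alpha\cdot\xi}=\sum_\pm e^{\mp it|\xi|}\frac12(1\pm\alpha\cdot\xi/|\xi|)$. After a bounded subdivision we may assume that the cube is small compared to $\lambda$. Rescale by $\mu$ the $n-1$ variables orthogonal to its center. In these variables the phase is, up to affine terms, $t\mu^2/\lambda$ times a uniformly smooth function with uniformly nondegenerate Hessian. Stationary phase gives the claim.

By interpolation with the $L^2$ bound, the $L^{\tp'}\to L^{\tp}$ norm is $\lesssim\mu^{n/p}\ang{t\mu^2/\lambda}^{-\theta/2}$, because $\theta\le\kappa$. Since $\theta q'<2$, the $L^{q'}(-T,T)$ norm of this function is $\lesssim T^{1/q'}\mu^se_{\lambda,\mu}^2$. Apply Young's inequality in time and the $TT^*$ argument, and sum the squares over $Q$. This proves the lemma for free solutions.

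The term $H$ is handled by Minkowski's inequality. For $F^\nu$, compose the free estimate at scale $\mu$ with the dual of the free estimate at scale $\nu$, using the first inequality in \eqref{cubes}. This gives the stated bound for $\int_Ie^{-i(t-\tau)\alpha\cdot D}F^\nu(\tau)\,d\tau$. The Christ--Kiselev lemma \cite{CK} says that an integral operator which is bounded from a Banach-valued $L^{q_1}$ to a Banach-valued $L^{q_2}$, with $q_1<q_2$, obeys a comparable bound when its kernel is restricted to $\tau<t$ or to $\tau>t$. As $\tq'<2<\tq$, the bound passes to the Duhamel integral.
\end{proof}

\section{Space-time bounds for weak solutions}\label{sec:bounds}

Let $\psi$ be any weak solution. Being weakly continuous, it is bounded in $L^2$. For $\mu\le\lambda$ put
\[
 X_{\lambda,\mu}(I)=\mu^{-s/2}\bigl\||\psi_\lambda|_\mu\bigr\|_{L^{\tq}(I)},
 \qquad
 R_\lambda=\max_{\mu\le\lambda}\frac{X_{\lambda,\mu}(\I)}{e_{\lambda,\mu}} .
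\]
By \eqref{cubes}, $X_{\lambda,\mu}(\I)\lesssim\mu^{a/2}$, so we know a priori that
\begin{equation}\label{apriori}
 e_\lambda R_\lambda\lesssim\lambda^{a/2}.
\end{equation}
We shall use the operator $K$ on sequences given by
\[
 (Kc)_\lambda=\sum_{\lambda_1}K_{\lambda,\lambda_1}c_{\lambda_1},\qquad
 K_{\lambda,\lambda_1}=\min\Bigl(\frac\lambda{\lambda_1},\frac{\lambda_1}\lambda\Bigr)^{s/2}.
\]
It is bounded for each of the norms $\norm{\lambda^\gamma c_\lambda}_{\ell^r}$ with $|\gamma|<s/2$ and $1\le r\le\infty$.

\begin{proposition}\label{prop:R}
If $\delta$ is small enough, then $(R_\lambda)\in\ell^{\tq}$.
\end{proposition}

The proof occupies the rest of this section. It uses a frequency-dependent partition of time, a device due to Bahouri and Chemin \cite{BC}, adapted to the size of the coefficient as in Tataru \cite{Tataru}.

\subsection{The partition of time}

Fix $\lambda$ and write $T=T_\lambda$. Split $\I$ into intervals $I$ with
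\[
 T/2\le\int_Im^q\,dt\le T .
\]
Then $|I|\le T$, since $m\ge1$, and $\norm m_{L^q(I)}\le T^{1/q}$. Put
\[
 \eta_\lambda(I)=\Bigl(\int_Im^q\norm{\psi_\lambda}_2^{\tq}\,dt\Bigr)^{1/\tq},
 \qquad \eta_\lambda=\eta_\lambda(\I).
\]
Because $\tq\ge2$ and $\sum_\lambda\norm{\psi_\lambda(t)}_2^2\lesssim1$, we have $(\eta_\lambda)\in\ell^{\tq}$.

The function $\psi_\lambda$ is absolutely continuous in $L^2$, as $\Delta_\lambda(V\psi)\in L^1_tL^2_x$. Let $t_I$ minimize $\norm{\psi_\lambda(t)}_2$ on $I$. Then, using H\"older's inequality for the second term,
\begin{equation}\label{data}
 T^{1/\tq}\bigl(\norm{\psi_\lambda(t_I)}_2+\norm{M\beta\psi_\lambda}_{L^1(I;L^2)}\bigr)
 \lesssim\eta_\lambda(I).
\end{equation}
We apply Lemma \ref{lem:str} to $u=\psi_\lambda$ with $H=M\beta\psi_\lambda$, splitting $\Delta_\lambda(V\psi)$ according to the frequency $\nu$ of the potential.

\subsection{The case $\nu\le\lambda/32$}

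Let $F^\nu=\Delta_\lambda(V_\nu\psi)$. Only the pieces $\psi_{\lambda_1}$ with $\lambda/4\le\lambda_1\le4\lambda$ contribute. By \eqref{cubes} and H\"older's inequality in time,
\begin{equation}\label{low}
 \nu^{s/2}\bigl\||F^\nu|_\nu^*\bigr\|_{L^{\tq'}(I)}
 \lesssim T^{1/q}\sum_{\lambda_1\sim\lambda}X_{\lambda_1,\nu}(I).
\end{equation}

\subsection{The case $\nu>\lambda/32$}

Collect these terms into $F^\lambda=\sum_{\nu>\lambda/32}\Delta_\lambda(V_\nu\psi)$. Here $\psi_{\lambda_1}$ meets only those $V_\nu$ with $\nu\gtrsim\max(\lambda,\lambda_1)$. Hence
\[
 \norm{F^\lambda}_{\tp'}\lesssim m\sum_{\lambda_1}\max(\lambda,\lambda_1)^{-s}\norm{\psi_{\lambda_1}}_{\tp},
\]
and consequently
\begin{equation}\label{high}
 \lambda^{s/2}\bigl\||F^\lambda|_\lambda^*\bigr\|_{L^{\tq'}(I)}
 \lesssim T^{1/q}\sum_{\lambda_1}K_{\lambda,\lambda_1}X_{\lambda_1,\lambda_1}(I).
\end{equation}
The sum converges by \eqref{apriori}, since $a<s$.

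\subsection{Summation}

Insert \eqref{data}--\eqref{high} in Lemma \ref{lem:str}, use $2/\tq+1/q=1$, and take the $\ell^{\tq}$ norm over the intervals $I$. By Minkowski's inequality,
\[
 R_\lambda\lesssim\eta_\lambda
 +T\sum_{\nu\le\lambda/32}\ \sum_{\lambda_1\sim\lambda}e_{\lambda,\nu}e_{\lambda_1,\nu}R_{\lambda_1}
 +Te_\lambda\sum_{\lambda_1}K_{\lambda,\lambda_1}e_{\lambda_1}R_{\lambda_1}.
\]
For $\lambda_1\sim\lambda$ we have $e_{\lambda_1,\nu}\sim e_{\lambda,\nu}$ and $e_{\lambda_1}\sim e_\lambda$. Multiplying by $e_\lambda$ and using \eqref{e}, we find that $c_\lambda=e_\lambda R_\lambda$ satisfies
\begin{equation}\label{closed}
 c\le C\,e\eta+C\delta^{1-a/2}Kc,
\end{equation}
where $e\eta=(e_\lambda\eta_\lambda)$ and $C$ is independent of $\delta$.

By \eqref{exps} we can fix $\delta$ so that $C\delta^{1-a/2}K$ has norm at most $1/2$ for both $\norm{\lambda^{-a/2}c_\lambda}_{\ell^\infty}$ and $\norm{\lambda^\omega c_\lambda}_{\ell^{\tq}}$. The first of these norms is finite by \eqref{apriori}, so iteration of \eqref{closed} gives
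\[
 c\le C\sum_{j\ge0}(C\delta^{1-a/2}K)^j(e\eta).
\]
Since $e_\lambda\sim\lambda^{-\omega}$ and $(\eta_\lambda)\in\ell^{\tq}$, the right side is finite in the second norm. This proves Proposition \ref{prop:R}.

\section{Conservation of charge}\label{sec:charge}

We estimate the flux of charge through frequency $\Lambda$. The argument is modeled on the proofs of energy conservation for the Euler equations in \cite{CET,CCFS}. By \eqref{dirac},
\[
 \frac d{dt}\norm{S_\Lambda\psi}_2^2
 =2\sum_\nu\operatorname{Im}\ang{V_\nu\psi,S_\Lambda^2\psi}.
\]
Since $S_\Lambda\psi(t)\to\psi(t)$ in $L^2$ for every $t$, the charge is constant provided
\begin{equation}\label{goal}
 \liminf_{\Lambda\to\infty}\Phi_\Lambda=0,\qquad\text{where}\quad
 \Phi_\Lambda=\sum_\nu\int_{\I}\bigl|\operatorname{Im}\ang{V_\nu\psi,S_\Lambda^2\psi}\bigr|\,dt .
\end{equation}

\subsection{The case $\nu>\Lambda/32$}

In these terms $\psi_\lambda$ meets only those $V_\nu$ with $\nu\gtrsim\max(\lambda,\Lambda)$. Since $e_\lambda\lesssim1$, we have $\norm{\psi_\lambda}_{L^{\tq}_tL^{\tp}_x}\lesssim\lambda^{s/2}R_\lambda$. By H\"older's inequality, the contribution to $\Phi_\Lambda$ is
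\begin{equation}\label{fluxhigh}
 \lesssim\Bigl(\sum_\lambda\max(\lambda,\Lambda)^{-s}\lambda^{s/2}R_\lambda\Bigr)
 \Bigl(\sum_{\lambda_1\lesssim\Lambda}\lambda_1^{s/2}R_{\lambda_1}\Bigr)
 \lesssim(KR)_\Lambda^2 .
\end{equation}

\subsection{The case $\nu\le\Lambda/32$}

As $V_\nu$ is Hermitian,
\[
 2i\operatorname{Im}\ang{V_\nu\psi,S_\Lambda^2\psi}=\ang{[S_\Lambda^2,V_\nu]\psi,\psi}.
\]
The symbol of $S_\Lambda^2$ is locally constant outside $\Lambda\le|\xi|\le2\Lambda$. So in both factors only the pieces $\psi_\lambda$ with $\Lambda/4\le\lambda\le4\Lambda$ contribute. If $k_\Lambda$ is the kernel of $S_\Lambda^2$, then
\[
 [S_\Lambda^2,V_\nu]f=\int k_\Lambda(h)\bigl(V_\nu(\cdot-h)-V_\nu\bigr)f(\cdot-h)\,dh .
\]
Here $\norm{V_\nu(\cdot-h)-V_\nu}_p\lesssim|h|\nu^{1-s}m_\nu$ and $\int|h||k_\Lambda|\,dh\lesssim\Lambda^{-1}$. By \eqref{cubes},
\[
 |\ang{[S_\Lambda^2,V_\nu]\psi,\psi}|
 \lesssim\frac\nu\Lambda\,m_\nu\,\nu^{-s}\sum_{\lambda\sim\Lambda}|\psi_\lambda|_\nu^2 .
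\]
After integration in time, the contribution to $\Phi_\Lambda$ is
\begin{equation}\label{fluxlow}
 \lesssim B_\Lambda\,(KR)_\Lambda^2,\qquad
 B_\Lambda=\sum_{\nu\le\Lambda}d_\nu\norm{m_\nu}_{L^q},\qquad
 d_\nu=\Lambda^{-1}\nu^{1+a}\ang{\nu w_\Lambda}^{-\theta}.
\end{equation}
The sequence $d_\nu$ grows geometrically up to $\nu\sim1/w_\Lambda$, and from there on it is comparable to a multiple of $\nu^{1+a-\theta}$. Moreover,
\[
 d_\nu\sim\Lambda^{(2a-1)/(2-a)}\le1\quad(\nu\sim1/w_\Lambda),
 \qquad
 d_\Lambda\sim\Lambda^{-2\omega}\le1 .
\]
These two bounds correspond to \eqref{ball} and \eqref{plate}, respectively. They imply $d_\nu\lesssim1$ for all $\nu\le\Lambda$.

\subsubsection{The subcase $\kappa\ne3/2$}

If $\kappa>3/2$, then $\theta>3/2=1+a$. If $\kappa<3/2$, then $a<1/2$ and $\theta=a(2-a)/(1-a)<1+a$. Either way $\sum d_\nu$ is bounded by two geometric series, and $B_\Lambda\lesssim1$.

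\subsubsection{The subcase $\kappa=3/2$}

Now $q\ge\max(p,2)$ by hypothesis. The embedding $W^{s,p}\subset B^s_{p,\max(p,2)}$ gives $\sum_\nu m_\nu^q\lesssim m^q$, so $\sum_\nu\norm{m_\nu}_{L^q}^q<\infty$. By H\"older's inequality, $B_\Lambda\lesssim(\log\Lambda)^{1/q'}$ for $\Lambda\ge2$.

\subsection{Proof of Theorem \ref{thm:pos}}

In all cases \eqref{fluxhigh} and \eqref{fluxlow} give $\Phi_\Lambda\lesssim(\log\Lambda)^{1/q'}(KR)_\Lambda^2$ for $\Lambda\ge2$. Since $\tq=2q'$, Proposition \ref{prop:R} yields
\[
 \sum_{\Lambda\ge2}\frac{\Phi_\Lambda^{q'}}{\log\Lambda}
 \lesssim\sum_\Lambda(KR)_\Lambda^{\tq}<\infty .
\]
The dyadic sum $\sum1/\log\Lambda$ diverges, so \eqref{goal} holds. Thus every weak solution has constant charge. Applied to the difference of two solutions, this gives uniqueness.

For existence, fix $t_0$ and $f$. The potential $S_\Lambda V$ is Hermitian and lies in $L^1_tL^\infty_x$, so it has a solution $\psi^\Lambda$ with $\psi^\Lambda(t_0)=f$ and $\norm{\psi^\Lambda(t)}_2=\norm f_2$. For each Schwartz function $\varphi$,
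\[
 \Bigl|\frac d{dt}\ang{\psi^\Lambda,\varphi}\Bigr|\le C_\varphi\,m(t)\norm f_2
\]
uniformly in $\Lambda$. By the Arzel\`a--Ascoli theorem a subsequence converges weakly in $L^2$, uniformly in $t$, to a weakly continuous $\psi$ with $\psi(t_0)=f$. Since $S_\Lambda V\to V$ in $L^1_tL_x^{\max(p,2)}$, the limit solves \eqref{dirac}. This proves Theorem \ref{thm:pos}, and with it Theorem \ref{thm:main}.

\end{document}
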